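\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\calS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}

\title[Rational distances and $p$-adic density]{Rational distances and $p$-adic density on $K3$ surfaces with two genus one fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The points at rational distance from the vertices of a triangle correspond to rational points of a $K3$ surface. Corvaja, Turchet and Zannier decided when they are dense in the plane, and asked about weak approximation. We prove that, whenever they are dense in the plane, the rational points of the surface are $p$-adically dense for all primes $p$ outside a set with $O(x^{7/8+\eps})$ elements up to $x$. This is a case of a general theorem on $K3$ surfaces with two genus one fibrations over a number field. After a finite extension it applies, for instance, to the general surface of tridegree $(2,2,2)$. For every large $p$, we also show that the rational points are dense in all but $O(p^{1+\eps})$ of the roughly $p^2$ residue discs.
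\end{abstract}

\maketitle

\section{Introduction}

Let $P_1,P_2,P_3$ be three non-aligned points of the Euclidean plane. Completing work of Almering \cite{Al} and Berry \cite{Be}, Corvaja, Turchet and Zannier \cite{CTZ} proved that the points at rational distance from $P_1,P_2,P_3$ are dense exactly when the triangle is {\it admissible}. This means that the form $\|x\overrightarrow{P_1P_3}+y\overrightarrow{P_2P_3}\|^2$ is defined over $\Q$ and represents a non-zero square. In suitable coordinates, the problem is then to solve in rational numbers the system
\begin{equation}\label{E.system}
(x-a_i)^2+\Delta(y-b_i)^2=z_i^2,\qquad i=1,2,3,
\end{equation}
where $a_i,b_i,\Delta\in\Q$ and $\Delta>0$. The minimal smooth projective model $\calS_3$ of \eqref{E.system} is a $K3$ surface, and \cite{CTZ} raises the question of weak approximation on it.

This is an instance of a central problem on $K3$ surfaces. Skorobogatov \cite{Sk} conjectured that their rational points are dense in the Brauer--Manin set. By the finiteness theorem of \cite{SZ}, this predicts that a $K3$ surface $X$ over a number field $k$, with $X(k)\ne\emptyset$, has $X(k)$ dense in $X(k_v)$ for all but finitely many places $v$.

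The published evidence concerns special surfaces. Swinnerton-Dyer \cite{SD} proved $2$-adic density for three diagonal quartics. Pannekoek \cite{Pa} obtained density at infinitely many primes for some Kummer surfaces $\mathrm{Kum}(E\times E)$. Very recently Konstantinou, Navone and Spencer \cite{KNS} treated $\mathrm{Kum}(E\times E)$ for every $E/\Q$ without complex multiplication. They obtain $p$-adic density for a set of primes of density one, and for all large primes if $E$ has a rational point of order two. The arguments of \cite{Pa,KNS} produce quadratic twists of the single curve $E$ with dense rational points. This structure is absent on a general elliptic $K3$ surface, and also on $\calS_3$ for a general triangle.

\smallskip

We say that a set of primes, or of places of $k$, is {\it sparse} if for every $\eps>0$ it has $O(x^{7/8+\eps})$ elements of norm at most $x$.

\begin{thm}\label{T.triangle}
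For every admissible triangle, $\calS_3(\Q)$ is dense in $\calS_3(\Q_p)$ for all primes $p$ outside a sparse set.
\end{thm}

For these primes, every non-singular solution of \eqref{E.system} modulo a power of $p$ thus comes from a point with rational distances from the three vertices.

\smallskip

Theorem \ref{T.triangle} is a case of a general result. A {\it rational curve over $k$} is the image of a non-constant $k$-morphism $\PP^1\to X$. We call a point $x\in X(\bar k)$ {\it mobile} if some genus one fibration $X\to\PP^1$ over $k$ is smooth at $x$, and its fibre through $x$ is
\begin{itemize}
\item either of multiplicative type,
\item or a smooth fibre on which some $k$-section of the Jacobian fibration is non-zero.
\end{itemize}
If $v$ is a place of degree one and of good reduction, with $k_v=\Q_p$, then $X(k_v)$ is the disjoint union of $p^2+O(p)$ residue discs, indexed by $X(\Fp)$.

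\begin{thm}\label{T.main}
Let $X$ be a $K3$ surface over a number field $k$. Assume that
\begin{itemize}
\item[(i)] $X$ has two non-isotrivial genus one fibrations $\pi,\pi':X\to\PP^1$ over $k$, and no curve is contracted by both;
\item[(ii)] $X$ contains infinitely many rational curves over $k$.
\end{itemize}
Then the following hold.
\begin{itemize}
\item[(a)] For every $\eps>0$ and every place $v$ of degree one and large norm $p$, the closure of $X(k)$ in $X(k_v)$ contains all but at most $p^{1+\eps}$ of the residue discs.
\item[(b)] Suppose also that the Jacobian fibrations of $\pi$ and $\pi'$ each have a non-zero section over $k$, and that every point of $X$ is mobile. Then $X(k)$ is dense in $X(k_v)$ for all places $v$ of degree one outside a sparse set.
\end{itemize}
\end{thm}

The fibrations need not have sections, nor Jacobians of positive rank. Recall also that the places of degree one have density one.

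\smallskip

{\bf Addendum to Theorem \ref{T.main}}. Under (i), condition (ii) always holds after a finite extension of $k$.

\smallskip

The first case of the next statement covers an $18$-dimensional family of $K3$ surfaces, whose very general member has Picard number $3$.

\begin{cor}\label{C.examples}
The conclusions of Theorem \ref{T.main} hold in the following cases.
\begin{enumerate}
\item $X\subset(\PP^1)^3$ is a smooth surface of tridegree $(2,2,2)$, the singular fibres of its three projections are irreducible nodal curves, and $k$ contains a certain number field depending on $X$.
\item $X$ contains a rational curve over $k$, it has a non-isotrivial genus one fibration over $k$ whose Jacobian has a non-zero $k$-section, and $\mathrm{Aut}(X/k)$ preserves no non-empty proper closed subset of $X$.
\end{enumerate}
\end{cor}

We treat one place at a time, and we do not show that the exceptional set is finite. Weak approximation itself therefore remains open for these surfaces. Remark \ref{R.sparse} explains where the exceptional primes come from.

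\smallskip

{\tt The method}. We move rational points by multiplication along the fibres of the two fibrations, as in \cite{BT,SD}. The study of the orbits modulo $p$ owes its general plan to the work of Bourgain, Gamburd and Sarnak on the Markoff surface \cite{BGS}. There the fibres are tori, with only two possible orders. Here the orders vary with the fibre. The steps are as follows.

\begin{enumerate}
\item We find points of almost maximal order on rational curves (section \ref{S.order}). For a single curve this is a problem of Artin type. We use many independent curves at once, following an idea of Gupta and Murty \cite{GM1,GM2}.
\item Passing from points modulo $p$ to whole discs requires excluding a Wieferich-type condition (section \ref{S.discs}). It is governed by a form of Voloch's $p$-descent map \cite{Vo}, whose link with tangencies is studied in \cite{UV}. We bound its zeros by Stepanov's method, as Heath-Brown \cite{HB} did for the truncated logarithm.
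\item We spread these discs over most fibres (section \ref{S.proof}). Simple connectedness enters much as in the proofs of the Hilbert Property in \cite{CZ2,De}.
\item We show that a missing disc would produce too many others. This uses Lemma \ref{L.gcd}, an elliptic analogue of the bound of Corvaja and Zannier \cite{CZ1} for points of small order on curves in a torus.
\end{enumerate}

Theorem \ref{T.triangle} and Corollary \ref{C.examples} are deduced in section \ref{S.S3}.

\section{Preliminary geometrical considerations}

Until section \ref{S.S3}, $X,\pi,\pi'$ satisfy (i) and (ii). These hypotheses are symmetric, so each statement also holds with $\pi$ and $\pi'$ exchanged. We write $E_s=\pi^{-1}(s)$ and $E'_t=\pi'^{-1}(t)$. By (i), the map $(\pi,\pi')$ is finite.

The letter $v$ denotes a place of degree one, whose norm $p$ is large in terms of all the fixed data. In particular these data have good reduction at $v$. Implied constants do not depend on $v$, and $o(1)$ refers to $p\to\infty$.

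\smallskip

{\tt Multiplication along the fibres}. Let $X^\pi\subset X$ be the open set where $\pi$ is smooth, and let $J\to\PP^1$ be the N\'eron model of the Jacobian of the generic fibre. Since $\pi$ is relatively minimal without multiple fibres, $X^\pi$ is a torsor under $J$. An {\it Abel map} of degree $d\ge1$ is a $k$-morphism $\psi:X^\pi\to J$ over $\PP^1$ with $\psi(x+a)=\psi(x)+da$. A divisor $D$ of degree $d$ on the fibres gives the Abel map $x\mapsto dx-D$. Adding a section of $J$ to an Abel map gives another one. For $j\in\Z$ we put
\[
\tau_j:X^\pi\to X^\pi,\qquad \tau_j(x)=x+j\psi(x).
\]
Then $\tau_j(x+a)=\tau_j(x)+(1+jd)a$, so $\tau_j$ is \'etale over $\Z_p$ if $p\nmid 1+jd$. We fix $\psi$, and similarly $J',\psi',d',\tau'_j$ for $\pi'$.

\smallskip

{\tt Covers of the fibres}. The first lemma is over $\C$.

\begin{lem}\label{L.top}
Let $\Sigma\subset\PP^1$ be finite and $X^\circ=X\setminus\pi'^{-1}(\Sigma)$. The following holds for all $s$ outside a finite set depending only on $\Sigma$. If $\tilde E\to E_s$ and $X'\to X^\circ$ are connected finite \'etale covers, then $\tilde E\times_XX'$ is connected.
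\end{lem}

\begin{proof}
Choose an affine open set $U\subset\PP^1$ over which $\pi$ is smooth and the reduced curve $\pi'^{-1}(\Sigma)$ is \'etale. Then $X_U\to U$ and $X^\circ_U\to U$ are fibre bundles. For $s\in U$, the kernel $I$ of $\pi_1(E_s\cap X^\circ)\to\pi_1(E_s)$ is therefore the kernel of $\pi_1(X_U^\circ)\to\pi_1(X_U)$. As $\pi_1(X_U^\circ)\to\pi_1(X^\circ)$ is surjective, the image of $I$ in $\pi_1(X^\circ)$ is normal.

By (i), every component of $\pi'^{-1}(\Sigma)$ meets $E_s$, so this image contains a meridian of each component. Since $X$ is simply connected, the image is the whole of $\pi_1(X^\circ)$. Finally, $I$ is contained in the fundamental group of the preimage of $X^\circ$ in $\tilde E$.
\end{proof}

We shall use the following standard consequence of Abhyankar's lemma \cite[XIII]{SGA} and of the Weil bound.

\begin{lem}\label{L.weil}
Let $C_0$ be the complement of an \'etale divisor in a smooth projective curve over $\Z_p$, and let $C\to C_0$ be finite \'etale of degree $e$. If the generic fibre of $C$ is geometrically connected, so is the special fibre, the cover is tame, and $\#C(\Fp)=p+O(e\sqrt p)$. The constant depends only on the genus and the number of punctures of $C_0$.
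\end{lem}

Let $V\subset\PP^1$ be the open set over which $\pi'$ is smooth.

\begin{lem}\label{L.pairs}
There is a fixed curve in $\PP^1\times\PP^1$ such that the following holds for all $(s_1,s_2)\in\PP^1(\Fp)^2$ outside its reduction. The fibres $E_{s_i}$ are smooth. If $\phi_i:\tilde E_i\to E_{s_i}$ are geometrically connected \'etale covers of degrees $h_i$, and $1\le M<p$, then the curve
\[
\mathcal C=\{(y_1,y_2,z):\ \pi'\phi_1(y_1)=\pi'\phi_2(y_2)=t\in V,\ \ z\in J'_t,\ \ \phi_1(y_1)-\phi_2(y_2)=Mz\}
\]
is geometrically irreducible and has $p+O(h_1h_2M^2\sqrt p)$ points over $\Fp$.
\end{lem}

\begin{proof}
Let $B_s$ be the set of branch points in $V$ of $\pi':E_s\to\PP^1$. A given $t\in V$ lies in $B_s$ only when $s$ is a critical value of $\pi|_{E'_t}$, hence for finitely many $s$. So there is a dense open set of pairs $(s_1,s_2)$ over which $B_{s_1}$ and $B_{s_2}$ are disjoint, and form an \'etale divisor together with $\PP^1\setminus V$. We shrink it so that Lemma \ref{L.top} applies to $s_1$ and $s_2$, with $\Sigma=\PP^1\setminus V$, and we spread it out.

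The points $s_i$ and the \'etale covers $\phi_i$ lift to $\Z_p$. Over the complement of the divisor, $\mathcal C$ is finite \'etale of degree $O(h_1h_2M^2)$. By Lemma \ref{L.weil} it suffices to prove irreducibility over $\C$.

Choose a connected finite \'etale cover $V'\to V$ over which $\pi'$ has a section, for instance a component of $\psi'^{-1}(0)$. Then $X'=X^\circ\times_VV'$ is an elliptic scheme over $V'$. We view it as a cover of $X^\circ$ through multiplication by $M$ followed by the projection. Put $Y_i=\tilde E_i\times_XX'$.

The covers $Y_i\to V'$ have disjoint branch loci. Hence the function fields of their Galois closures intersect in the function field of an \'etale cover $W\to V'$, and are linearly disjoint over it. By Lemma \ref{L.top}, applied to $X'\times_{V'}W$, each $Y_i\times_{V'}W$ is irreducible. Therefore $Y_1\times_{V'}Y_2$ is irreducible. It maps onto $\mathcal C$ by $((y_1,\zeta_1),(y_2,\zeta_2))\mapsto(y_1,y_2,\zeta_1-\zeta_2)$.
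\end{proof}

We call these pairs {\it general}. For any $S\subset\PP^1(\Fp)$, only $O(\#S)$ pairs in $S\times S$ are not general.

Let $H\subset E_s(\Fp)$ be a coset of a subgroup $G$ of index $h$, and take the origin in $H$. The Lang isogeny factors as $E_s\to E_s/G\to E_s$. The second map is \'etale of degree $h$, and maps the rational points $h$-to-one onto $H$. So, for a general pair and cosets $H_i\subset E_{s_i}(\Fp)$ of indices $h_i$, we obtain
\begin{equation}\label{E.pairs}
h_1h_2\cdot\#\{(x_1,x_2,z)\}=p+O(h_1h_2M^2\sqrt p).
\end{equation}
Here $x_i\in H_i$ lie in one fibre $E'_t$ with $t\in V$, and $z\in J'_t(\Fp)$ satisfies $x_1-x_2=Mz$.

\section{Residue discs and the orders of the fibres}

Let $\Omega$ be the closure of $X(k)$ in $X(\Q_p)$. We say that $x\in X(\Fp)$ is {\it covered} if its residue disc lies in $\Omega$, and {\it missing} otherwise. The maps $\tau_j$ preserve rational points, and an \'etale map sends discs onto discs. Hence
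\begin{equation}\label{E.forward}
\text{if $x\in X^\pi(\Fp)$ is covered and $p\nmid1+jd$, then $\tau_j(x)$ is covered.}
\end{equation}

Only finitely many fibrations and Abel maps will be used. Let $c$ be the product of the degrees of these maps and of the orders of the component groups of these fibrations. For an integer $N$ in the Hasse interval $|N-p-1|\le2\sqrt p$ we write
\[
N=N_1N_2,
\]
where $N_1$ is the largest divisor of $N$ composed of primes $\ell$ such that either $\ell\mid c$, or $\ell\mid p-1$ and $\ell^2\mid N$.

The {\it order} of a smooth or multiplicative fibre over $\Fp$ is the number $N$ of rational points on the identity component of $J_s$. It lies in the Hasse interval. If $p\mid N$ then $N=p$, and we call the fibre {\it anomalous}; such a fibre is smooth. We have $J_s(\Fp)=G_1\times G$, where $G$ has order $N_2$, and $\#G_1$ is prime to $N_2$. The group $G$ is cyclic: for a smooth fibre, a non-cyclic $\ell$-part forces $\ell^2\mid N$ and, by the Weil pairing, $\ell\mid p-1$. Let $G^*$ be the set of generators of $G$, so that $\#G^*\ge N_2p^{-o(1)}$.

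\begin{lem}\label{L.back}
Let $y\in X^\pi(\Fp)$ be a missing point on a smooth or multiplicative fibre. If the fibre is anomalous, assume that $\psi(y)\ne0$. Then the fibre contains a point $y_0$ such that all the points of $y_0+G^*$ are missing. This holds for any genus one fibration and any Abel map.
\end{lem}

\begin{proof}
Since $d$ is prime to $N_2$, we can write $y=y_0+g$ with $g\in G$ and $\psi(y_0)\in G_1$. Given $h\in G^*$, choose $j$ divisible by $\#G_1$ with $(1+jd)h=g$. Then $\tau_j(y_0+h)=y$. If the fibre is not anomalous, we may also arrange that $p\nmid1+jd$. If it is anomalous this is automatic, because $g\ne0$. Now apply \eqref{E.forward}.
\end{proof}

\begin{lem}\label{L.count}
\begin{enumerate}
\item Each integer is the order of at most $p^{1/2+o(1)}$ smooth fibres of $\pi$ over $\Fp$.
\item At most $p^{o(1)}(m+\sqrt p)$ smooth fibres of $\pi$ have $N_2\le m$.
\item Let $0<\theta<1/2$. There are at most $x^{1/2+\theta+o(1)}$ primes $p\le x$ whose Hasse interval contains an integer with $N_2\le p^\theta$.
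\end{enumerate}
\end{lem}

\begin{proof}
At most $p^{1/2+o(1)}$ elliptic curves over $\Fp$ have a given order \cite[Prop.~1.9]{Le}, and the $j$-map of $\pi$ is non-constant of bounded degree. This gives (1).

For (2), Rankin's trick shows that only $p^{o(1)}$ integers up to $2p$ are composed of primes dividing $c(p-1)$. If $N_2\le m$ then $N_1\gg p/m$, and such an $N_1$ has $O(m/\sqrt p+1)$ multiples in the Hasse interval. Now use (1).

For (3), let $r$ be the product of the primes dividing $N_1$ and not $c$. Then $r\le\sqrt N$ and $p\equiv1\pmod r$. So given $N_1$ and $N_2$ there are $O(\sqrt x/\mathrm{rad}(N_1))$ possible primes $p\le x$. Finally $\sum_{n\le2x}1/\mathrm{rad}(n)=x^{o(1)}$, since $\sum_n n^{-\eps}/\mathrm{rad}(n)$ converges for every $\eps>0$.
\end{proof}

\section{Points of large order on rational curves}\label{S.order}

\subsection{Independent rational curves. Proof of the Addendum}
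All but finitely many rational curves on $X_{\bar k}$ are images of maps $R:\PP^1\to X$ such that $\pi'\circ R$ is non-constant and $\psi'\circ R$ has infinite order. Indeed, only finitely many rational curves lie in fibres. If $\psi'\circ R$ has finite order $n$, we get a non-constant map from $\PP^1$ to the modular curve $X_1(n)$, so $n\le12$, and this leaves finitely many curves.

By (ii) we can fix such a map $R$ over $k$. Put
\[
R_j=\tau'_j\circ R:\PP^1\to X,\qquad f_j=\pi\circ R_j,\qquad P_j=\psi\circ R_j.
\]
Let $L=\bar k(u)$ be the function field of the source. The $R_j$ are distinct $L$-points of the genus one curve $E'_L$ obtained from $\pi'$ by the base change $\pi'\circ R$. Their heights tend to infinity, so $\deg f_j\to\infty$. As $\pi'\circ R_j=\pi'\circ R$, the degree of $R_j$ onto its image is bounded. Hence the degree of that image over the base of $\pi$ tends to infinity.

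Every projective $K3$ surface in characteristic zero contains infinitely many rational curves \cite{CGL} (see \cite{BT} for elliptic ones). So, even without (ii), a map $R$ as above exists over a finite extension of $k$. The curves $R_j$ then prove the Addendum.

\smallskip

Let $K=\bar k(s)$ be the function field of the base of $\pi$. Since $\pi$ is not isotrivial, $J(K)$ is finitely generated, and the monodromy group has finite index in $\SL_2(\Z)$.

\begin{lem}\label{L.division}
Only finitely many fields of genus zero have the form $K(Q)$, where $Q\in J(\bar K)$ and $\ell Q\in J(K)$ for some prime $\ell$.
\end{lem}

\begin{proof}
Each $\ell$ gives finitely many fields. Let $\ell$ be large and $Q\notin J(K)$. The Galois group acts on the affine plane $Q+J[\ell]$ with linear part $\SL_2(\mathbb F_\ell)$. Either it contains all translations, or it contains none and fixes the fixed point of its central involution. So $[K(Q):K]\ge\ell^2-1$.

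Let $e_a\in\{2,3,4,6,\infty\}$ be the order of the local monodromy at a singular value $a$. Inertia at $a$ has at most $\ell^2/e_a+O(\ell)$ orbits on the plane. By Riemann--Hurwitz, the genus $g$ of $K(Q)$ satisfies
\[
2g-2\ge\ell^2\Big(\sum_a(1-1/e_a)-2\Big)-O(\ell).
\]
The coefficient of $\ell^2$ is positive, since otherwise the monodromy group would be virtually abelian.
\end{proof}

\begin{prop}\label{P.supply}
For every $r$ there are arbitrarily large indices $j_1,\dots,j_r$ such that the fibre product $B$ of the maps $f_{j_i}$ is geometrically irreducible, and $P_{j_1},\dots,P_{j_r}$ are linearly independent in $J(\bar k(B))$.
\end{prop}

\begin{proof}
Let $W\to\PP^1$ be a connected cover of degree at least $2$ of the base of $\pi$. We claim that only finitely many $f_j$ factor through $W$. Apply Lemma \ref{L.top}, with the fibrations exchanged, to the cover of $X$ induced by $W$. It shows that $E'_L\times_{\PP^1}W$ is geometrically irreducible. It also shows that its normalization is ramified over $E'_L$, for otherwise we could take it as $\tilde E$. So this curve has genus at least $2$. It is not isotrivial, because it dominates $E'_L$. By the Mordell conjecture over function fields \cite{Gr}, it has finitely many $L$-points, and the claim follows.

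Suppose that $j_1,\dots,j_{r-1}$ have been chosen, and write $L_j$ for $L$ viewed as an extension of $K$ through $f_j$. Let $F/K$ be a finite Galois extension containing $L_{j_1},\dots,L_{j_{r-1}}$ and the fields of Lemma \ref{L.division}. By the claim, $L_j\cap F=K$ for large $j$. Thus $L_j$ and $F$ are linearly disjoint, and the new fibre product is irreducible.

If $P_j$ depended on the previous points, some multiple $mP_j$ with $m\ge1$ would lie in $J(L_j\cap F)=J(K)$. Take $m$ minimal with $mP_j\in J(K)$. If a prime $\ell$ divides $m$, then $Q=(m/\ell)P_j$ generates a subfield of $L_j$. This subfield has genus zero, so it lies in $F$, and $Q\in J(K)$, against minimality. Hence $P_j\in J(K)$. Then the image of $R_j$ has degree at most $d^2$ over the base of $\pi$, which is false for large $j$.
\end{proof}

We always take the indices so large that the image of $R_{j_i}$ is not contained in the ramification curve of $(\pi,\pi')$. We rename the curves $R_1,\dots,R_r$.

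\subsection{Large orders}

\begin{prop}\label{P.order}
Let $\eps>0$. There are curves $R_1,\dots,R_r$ as above such that, for every $v$ of large norm, there is an index $i$ for which $P_i(u)$ has order at least $p^{1-\eps}$ for $\gg p$ values $u\in\Fp$.
\end{prop}

\begin{proof}
We may assume $\eps<1$. Put $\eta=\eps/5$, $r_0=\lceil2/\eta\rceil$ and $r=r_0^2+1$, and apply Proposition \ref{P.supply}. Replace $B$ by a smooth open subset over which the fibres of $J$ are smooth. It has $p+O(\sqrt p)$ points $b$ over $\Fp$. Let $N_b$ be the order of the fibre at $b$.

\smallskip

{\it For all but $o(p)$ points $b$, any $r_0$ of the points $P_i(b)$ generate a group of order greater than $2p^{1-\eta}$.} Otherwise, by the box principle, these points satisfy a non-trivial relation with coefficients at most $T=(2p^{1-\eta})^{1/r_0}$ in absolute value. For large $p$ the height pairing of the $P_i$ is unchanged by reduction. So the corresponding combination of sections is non-zero modulo $v$, and vanishes at $O(T^2)$ points. In total we lose $O(T^{r_0+2})=O(p^{1-\eta^2})$ points.

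\smallskip

{\it For all but $o(p)$ points $b$, no square $e^2$ with $e>p^\eta$ divides $N_b$.} The Hasse interval contains $O(p^{1/2-\eta}+p^{1/3})$ integers with such a divisor and $e\le p^{1/3}$. If $e>p^{1/3}$, the cofactor is $O(p^{1/3})$ and determines $e$ up to three choices. We conclude by Lemma \ref{L.count}(1).

\smallskip

{\it For at least $p/3$ points $b$, the product of the primes $\ell\le p^\eta$ dividing $N_b$ is at most $p^{2\eta}$.} The monodromy group over $B$ has finite index in $\SL_2(\Z)$. So, for $\ell$ beyond a fixed bound, the points of order $\ell$ form a geometrically connected cover of $B$. By Lemma \ref{L.weil}, $\ell$ divides $N_b$ for at most $p/(\ell-1)+O(\ell\sqrt p)$ points $b$. Hence the logarithm of the product has mean at most $(\eta+o(1))\log p$, and Markov's inequality applies.

\smallskip

Let $b$ have all three properties. The part of $N_b$ composed of primes up to $p^\eta$ is at most $p^{4\eta}$. There are at most $r_0$ other primes $\ell\mid N_b$, and each divides $N_b$ exactly once. For each of them, fewer than $r_0$ of the $P_i(b)$ have order prime to $\ell$, because those points generate a group of order at most $N_b/\ell\le2p^{1-\eta}$. So some $P_i(b)$ has order divisible by all these primes, hence at least $N_b/p^{4\eta}\ge p^{1-\eps}$. One index $i$ occurs for $\gg p$ points $b$, and $B$ has bounded degree over the $i$-th line.
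\end{proof}

\section{From points modulo $p$ to residue discs}\label{S.discs}

\subsection{Tangencies with torsion curves}
Let $E$ be a non-isotrivial elliptic curve over $k(u)$, and let $P\in E(k(u))$ have infinite order. We reduce both modulo $v$. We call $u_0\in\Fp$ a {\it tangency} if the fibre at $u_0$ is smooth, of order $N\ne p$, and $NP$ meets the zero section at $u_0$ with multiplicity at least $2$.

\begin{prop}\label{P.tangency}
The number of tangencies is $o(p)$.
\end{prop}

\begin{proof}
{\tt A differential of the third kind}. Write $E:y^2=f(x)=x^3+ax+b$, and put $\omega=dx/2y$. Extend $d/du$ to a derivation $\partial$ of the function field with $\partial x=0$. Set $\dot f=\partial f$ and $\nabla(g\,dx)=(\partial g)\,dx$. We write $\equiv$ for equality modulo differentials of functions whose poles have order bounded by an absolute constant.

As $E$ is not isotrivial, $\omega$ and $\nabla\omega$ form a basis of the differentials of the second kind modulo exact ones. They remain independent for $\equiv$ in large characteristic. Indeed they have the same span as $\omega$ and $x\omega$, and no function has a single simple pole.

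For a point $Q=(x_Q,y_Q)$ with $y_Q\ne0$, over any differential extension, put
\[
\theta_Q=\frac{y+y_Q}{x-x_Q}\,\omega .
\]
It has simple poles at $Q$ and $O$, with residues $1$ and $-1$. Removing the double pole of $\nabla\theta_Q$ by means of $d(y/(x-x_Q))$, we find
\[
\nabla\theta_Q\equiv\frac1{2y_Q}\Big(x_Q'(x-x_Q)+\frac{\dot f(x_Q)f(x)-f(x_Q)\dot f(x)}{(x-x_Q)f(x)}\Big)\omega .
\]
The last numerator is divisible by $x-x_Q$. So there is a unique scalar $C_Q$ such that $\nabla(\theta_Q+C_Q\omega)$ is congruent to a multiple of $\omega$. Moreover $y_QC_Q$ is a fixed polynomial in $x_Q,x_Q'$ with coefficients in $k(u)$, and this formula holds modulo $v$ as well. Put $\theta=\theta_P+C_P\omega$. There are $\nu,\alpha,\beta\in k(u)$ with
\[
\nabla\theta\equiv\nu\omega,\qquad\nabla^2\omega\equiv\alpha\nabla\omega+\beta\omega.
\]
Let $\delta\in k[u]$ be a common denominator of all these functions of $u$, which also vanishes at the singular fibres and at the zeros of $y_P$. We discard the zeros of $\delta$.

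\smallskip

{\tt A function vanishing at the tangencies}. Work modulo $v$, and expand differentials at $O$ as $\sum c_nz^{n-1}dz$, with $z=-x/y$. Put
\[
A=c_p(\omega),\qquad W=c_p(\theta)-c_1(\theta)^p.
\]
Here $A$ is the Hasse invariant, which is non-zero because $E$ is not isotrivial. The coefficients $c_p(\omega)$ and $c_p(\theta_P)$ are polynomials of degree $O(p)$ in $a,b,x_P,y_P$. So $A,A',W$ have poles only at $\infty$ and at the zeros of $\delta$, of order $O(p)$. The functional $c_p(\cdot)=\mathrm{Res}_O(z^{-p}\,\cdot\,)$ kills exact forms and turns $\nabla$ into $d/du$. Therefore
\begin{equation}\label{E.ode}
W'=\nu A,\qquad A''=\alpha A'+\beta A.
\end{equation}

Let $u_0$ be a tangency, and let $T$ be the $N$-torsion section over $\Fp[[u-u_0]]$ through $P(u_0)$. Then $P$ and $T$ agree modulo $(u-u_0)^2$, so $C_P(u_0)=C_T(u_0)$. Let $g$ have divisor $N(T)-N(O)$. The form $dg/(Ng)$ differs from $\theta_T$ by a multiple of $\omega$, and $\nabla(dg/g)=d(\partial g/g)\equiv0$. By uniqueness, $dg/(Ng)=\theta_T+C_T\omega$. So $\theta$ specializes at $u_0$ to a logarithmic differential. Such a differential is fixed by the Cartier operator, and hence has $c_p=c_1^p$. Thus $W(u_0)=0$.

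\smallskip

{\tt Independence}. Over $\C$, the solutions of \eqref{E.ode} are the pairs $(\int_\gamma\theta,\int_\gamma\omega)$ with $\gamma\in H_1(E_u\setminus\{O,P\},\C)$. The monodromy representation is an extension of $H_1(E_u,\C)$ by the trivial representation. It does not split. Otherwise, by duality, a non-zero multiple of $P$ would have a single-valued elliptic logarithm. That multiple would be infinitely divisible in the finitely generated group $E(\C(u))$.

The Zariski closure of the monodromy group maps onto $\SL_2$, and by non-splitting it is $\C^2\rtimes\SL_2$. This group is transitive on the solutions with $A\ne0$. So, for any such solution, $W,A,A'$ are algebraically independent over $\C(u)$.

Fix positive integers $D,I$, and consider the monomials
\begin{equation}\label{E.monomials}
u^iW^{e_0}A^{e_1}(A')^{e_2},\qquad 0\le i<I,\quad e_0+e_1+e_2=D.
\end{equation}
By \eqref{E.ode}, their images under the powers of $\delta\,d/du$ are universal polynomials in $u,W,A,A'$. Form the infinite matrix of these polynomials, with one column for each monomial. By what we have just shown, it has full column rank at every point of $\C^4$ where $\delta A\ne0$. By the Nullstellensatz, a power of $\delta A$ lies in the ideal generated by its maximal minors. This identity persists modulo $v$ for large $p$. Hence, for the functions $W,A$ in characteristic $p$, the monomials \eqref{E.monomials} are linearly independent over $\Fp(u^p)$.

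\smallskip

{\tt The auxiliary function}. The operator $\delta\,d/du$ preserves the degree in $W,A,A'$, and raises the degree in $u$ by at most a constant $c_0$. Take $D$ large and $I=\lfloor D^2/(10(c_0+1))\rfloor$. Let $\Psi$ be an $\Fp$-linear combination of the products of the monomials \eqref{E.monomials} with $u^{pj}$, for $0\le j<D$. There are at least $ID^3/2$ unknown coefficients.

For $0\le l<I$, substitute $W=0$ and $u^p=u$ in the formal expression of $(\delta\,d/du)^l\Psi$. We get a form of degree $D$ in $A,A'$, whose coefficients are polynomials in $u$ of degree less than $(c_0+1)I+D\le D^2/5$. The vanishing of all these forms imposes at most $I(D+1)D^2/5<ID^3/2$ linear conditions. So there is a non-trivial solution, and $\Psi\ne0$ by the previous step.

The function $\Psi$ has degree $O(Dp)$, with a constant independent of $D$. It vanishes to order at least $I$ at each tangency. So there are $O(p/D)$ tangencies once $p$ is large in terms of $D$, and $D$ is arbitrary.
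\end{proof}

\subsection{Many covered cosets}

\begin{prop}\label{P.forward}
Let $\eps>0$. For $p$ large there is a set $S\subset\PP^1(\Fp)$ with $\#S\gg p$ and the following property. For each $s\in S$, the fibre $E_s$ is smooth, and $E_s(\Fp)$ contains a coset $H_s$ of index $h_s\le p^\eps$ whose points are all covered.
\end{prop}

\begin{proof}
Let $R_i$ be given by Proposition \ref{P.order} for $\eps/2$. We keep the values $u_0$ provided there which also satisfy the following conditions:
\begin{itemize}
\item the two fibres through $x=R_i(u_0)$ are smooth and not anomalous, of orders $N$ and $N'$;
\item $f_i$ is \'etale at $u_0$, and $(\pi,\pi')$ is \'etale at $x$;
\item $u_0$ is not a tangency for $P_i$.
\end{itemize}
By Lemma \ref{L.count}(1) and Proposition \ref{P.tangency}, we lose only $o(p)$ values. We claim that $x$ is covered.

The map $(\pi,\pi')$ identifies the residue disc $\mathcal D$ of $x$ with a product of two discs. For $y\in\mathcal D$, the fibre of $\pi$ through $y$ meets $\mathcal D$ in $y+J^1$, where $J^1\simeq p\Z_p$ is the kernel of reduction in the Jacobian of that fibre. We have $\tau_{Nj}(y)=y+jN\psi(y)$. So if $y\in\Omega$ and $N\psi(y)$ generates $J^1$ topologically, then $y+J^1\subset\Omega$.

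Now $R_i(\PP^1(\Q_p))\subset\Omega$. Since $u_0$ is not a tangency, $NP_i(u)$ generates $J^1$ for all $u$ in the disc of $u_0$ outside one class modulo $p^2$. Hence $\Omega$ contains every point of $\mathcal D$ whose first coordinate avoids one class modulo $p^2$.

Consider next a fibre of $\pi'$ in $\mathcal D$. Since $p\nmid N'd'$, the point $N'\psi'(y)$ generates the kernel of reduction for all $y$ on this fibre outside one class modulo $p^2$. As $p>2$, some $y$ avoids both classes. So the whole fibre lies in $\Omega$, and the claim is proved.

By \eqref{E.forward}, and since $p\nmid N$, all the points of the coset $x+\Z\,P_i(u_0)$ are covered. Its index is at most $p^\eps$. Finally, $f_i$ has bounded degree, so these cosets lie in $\gg p$ different fibres.
\end{proof}

\section{The missing points. Proof of Theorem \ref{T.main}}\label{S.proof}

Let $n$ be the larger of the two numbers of fibres, of $\pi$ and of $\pi'$, that contain a missing point. Since $(\pi,\pi')$ is finite, there are $O(n^2)$ missing points.

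\subsection{Most fibres are covered}

\begin{prop}\label{P.mixing}
We have $n\le p^{0.99+o(1)}$.
\end{prop}

\begin{proof}
By symmetry it suffices to count fibres of $\pi'$. Apply Proposition \ref{P.forward} with $\eps=0.01$. Let $w=\sum_{s\in S}h_s\mathbf 1_{H_s}$, viewed as a measure on $X(\Fp)$. It is supported on covered points, and each point has mass at most $p^{0.01}$.

For $t\in V(\Fp)$ and $M\ge1$, let $q$ be the index of $MJ'_t(\Fp)$ in $J'_t(\Fp)$, which is also the order of $J'_t(\Fp)[M]$. Put
\[
\sigma(t,M)=q\sum_\kappa\Big(w(\kappa)-\frac{\#S}{q}\Big)^2=q\sum_\kappa w(\kappa)^2-2\,\#S\cdot w(E'_t)+(\#S)^2,
\]
where $\kappa$ runs over the cosets of $MJ'_t(\Fp)$ in $E'_t(\Fp)$.

We sum over $t$. The first term on the right gives the sum of the left-hand sides of \eqref{E.pairs} over $(s_1,s_2)\in S\times S$. The $O(p)$ pairs that are not general contribute $O(p^{1.02}M^2)$ each. Also $\sum_tw(E'_t)=\#S\,(p+O(\sqrt p))$. The main terms cancel, and we get
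\[
\sum_t\sigma(t,M)\ll p^{2.52}M^2,\qquad\text{so}\qquad\sum_t\sum_{M\le p^{0.04}}\sigma(t,M)\ll p^{2.64}.
\]
Thus all but $O(p^{0.75})$ values of $t$ satisfy $\sigma(t,M)\le p^{1.89}$ for every $M\le p^{0.04}$. Fix such a $t$. A subgroup of index $M$ contains $MJ'_t(\Fp)$. So, by Cauchy--Schwarz, every coset $\kappa\subset E'_t(\Fp)$ of a subgroup of index $M\le p^{0.04}$ satisfies
\begin{equation}\label{E.equi}
w(\kappa)=\frac{\#S}{M}+O(p^{0.97}).
\end{equation}
This also holds for $M>p^{0.04}$, because then $w(\kappa)$ and $\#S/M$ are both $O(p^{0.97})$.

Suppose moreover that $E'_t$ is not anomalous and has $N_2>p^{0.99}$. By Lemma \ref{L.count}, this excludes at most $p^{0.99+o(1)}$ further values of $t$. For every $y_0\in E'_t(\Fp)$, M\"obius inversion and \eqref{E.equi} give
\[
w(y_0+G^*)=\sum_{e\mid N_2}\mu(e)\,w(y_0+eG)=\#S\,\frac{\varphi(N_2)}{N}+O(p^{0.97+o(1)}).
\]
The main term is at least $p^{0.99-o(1)}$. So $y_0+G^*$ contains a covered point. By Lemma \ref{L.back}, $E'_t$ contains no missing point.
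\end{proof}

\subsection{Points of small subgroups on a curve}

\begin{lem}\label{L.gcd}
Let $(s_1,s_2)$ be a general pair, and let $H_i\subset E_{s_i}(\Fp)$ be cosets of subgroups $G_i$ with $m/2\le\#G_i\le m$. Then
\[
\#\{(x_1,x_2)\in H_1\times H_2:\ \pi'(x_1)=\pi'(x_2)\}\ll m^{2/3}+m^2/p .
\]
\end{lem}

\begin{proof}
For $m>p^{3/4}$ this follows from \eqref{E.pairs} with $M=1$. So let $m\le p^{3/4}$. We may assume that $m$ is large, and we work over $\bar{\mathbb F}_p$.

The equation $\pi'(x_1)=\pi'(x_2)$ defines a curve $\bar C\subset E_{s_1}\times E_{s_2}$ of bounded degree. By Lemma \ref{L.pairs}, $\bar C$ and its preimage under multiplication by $2$ are irreducible. So $\bar C$ is not a translate of an elliptic curve, and $\bar C^2>0$. Let $\Theta_0$ be the sum of the two coordinate curves. Since $\bar C\cdot\Theta_0$ is bounded, $c_1\bar C-\Theta_0$ is ample for a bounded $c_1$.

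Let $C$ be the normalization of $\bar C$, whose genus $g\ge1$ is bounded. Let
\[
\Phi:E_{s_1}\times E_{s_2}\to\mathcal A=E_{s_1}/G_1\times E_{s_2}/G_2
\]
be the quotient map, and let $\lambda:C\to\mathcal A$ be the induced map. It suffices to show that $\#\lambda^{-1}(y)\ll m^{2/3}$ for each $y\in\mathcal A$.

Let $\Theta$ be the sum of the coordinate curves of $\mathcal A$, and also its pull-back to $T=C\times\mathcal A$. Let $F$ be the class of a fibre of $T\to C$, and $\Gamma\subset T$ the graph of $\lambda$. Then $m\le\Theta\cdot\Gamma\ll m$. Every effective divisor on $T$ is nef, since a component which dominates $C$ can be moved off any given point by a translation of $\mathcal A$.

\smallskip

{\tt The auxiliary section}. Put $I=\lfloor\gamma m^{2/3}\rfloor$, where $\gamma>0$ is a small constant. Let $\mathcal L$ be the product of a line bundle of degree $I$ on $C$ and of $\mathcal O(D\Theta)$. Then $h^0(\mathcal L)\ge(I+1-g)D^2$. Consider the map
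\[
\iota:C\times C\to T,\qquad(a,a')\mapsto(a',\,y+\lambda(a')-\lambda(a)).
\]
On the diagonal, $\iota^*\mathcal L$ has degree $I$, and the conormal bundle has degree $2g-2$. So vanishing to order $I$ along the diagonal imposes at most $\sum_{i<I}(I+i(2g-2)+1)\ll I^2$ conditions. With a suitable $D\ll\sqrt I$, there is therefore a non-zero section $\Psi$ of $\mathcal L$ such that $\iota^*\Psi$ vanishes to order $I$ along the diagonal.

If $\lambda(a)=y$, then $\iota$ maps $\{a\}\times C$ isomorphically onto $\Gamma$, so $\Psi|_\Gamma$ vanishes to order $I$ at $a$. If $\Psi|_\Gamma\ne0$, we obtain
\[
\#\lambda^{-1}(y)\le\frac{\mathcal L\cdot\Gamma}{I}\ll\frac{Dm}{I}\ll m^{2/3},
\]
as required.

\smallskip

{\tt The zero estimate}. Suppose that $\Gamma$ lies in an irreducible component $Y$ of the divisor of $\Psi$. Let $\rho:T\to\mathcal A$ be the map $(a,z)\mapsto z-\lambda(a)$. Its fibres are the translates of $\Gamma$.

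If $\rho(Y)$ is a curve $Z$, then $Y=\rho^{-1}(Z)$, and
\[
I=\mathcal L\cdot(C\times\{0\})\ge Y\cdot(C\times\{0\})=Z\cdot\Phi_*\bar C\ge\frac{Z\cdot\Phi_*\Theta_0}{c_1}\ge\frac m{2c_1}.
\]
This is false for large $m$.

So $\rho|_Y$ is dominant. Its degree is $Y\cdot\Gamma\le\mathcal L\cdot\Gamma\ll\sqrt\gamma\,m^{4/3}$, which is less than $p$ for small $\gamma$. Hence $\rho|_Y$ is separable. Differentiating local equations of $Y$ along the fibres of $\rho$, we obtain a non-zero section of $(\mathcal O(Y)\otimes K_C)|_Y$. It vanishes on $\Gamma$, because $\Gamma$ is a fibre of $\rho$ contained in $Y$. Therefore
\[
m\le\Theta\cdot\Gamma\le\Theta\cdot Y\cdot(Y+(2g-2)F)\le\Theta\cdot\mathcal L\cdot(\mathcal L+(2g-2)F)\ll ID\ll\gamma^{3/2}m .
\]
This is false for small $\gamma$.
\end{proof}

\begin{cor}\label{C.growth}
Suppose that $n_0\ge1$ smooth fibres of $\pi$ have $N_2\ge m_0$ and each contain a set $y_0+G^*$ of missing points. Then
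\[
n\ge p^{-o(1)}\min(n_0m_0,\ m_0^{4/3},\ p).
\]
\end{cor}

\begin{proof}
For some $m\ge m_0$, we have $m/2\le N_2\le m$ on $n_1\gg n_0/\log p$ of these fibres. They contain at least $n_1mp^{-o(1)}$ points of the given sets, lying on at most $n$ fibres of $\pi'$. We count the pairs of these points on a common fibre of $\pi'$. Each of the $O(n_1)$ pairs of fibres that are not general contributes $O(m)$. By Cauchy--Schwarz and Lemma \ref{L.gcd},
\[
\frac{(n_1m)^2}{n}\le p^{o(1)}\big(n_1m+n_1^2(m^{2/3}+m^2/p)\big).\qedhere
\]
\end{proof}

\subsection{End of the proof}
By symmetry we may assume that $n$ is attained for $\pi$.

\smallskip

{\bf Part (a)}. It suffices to show that $n<p^{1/2+\eps}$ for every small $\eps>0$ and large $p$. Suppose not, and put $m_0=np^{-\eps/2}$. By Lemma \ref{L.count}, at least half of the $n$ fibres are smooth, not anomalous, and have $N_2\ge m_0$. By Lemma \ref{L.back} and Corollary \ref{C.growth},
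\[
n\ge p^{-o(1)}\min(nm_0,\ m_0^{4/3},\ p).
\]
The first two terms of the minimum exceed $n$ by a fixed power of $p$. So does the third, by Proposition \ref{P.mixing}. This is a contradiction.

\smallskip

{\bf Part (b)}. The points that are mobile for a given fibration and a given section of its Jacobian form an open set. Finitely many of these sets cover $X$, and they still do so modulo $v$. For each of these fibrations, and for $\pi$ and $\pi'$, we use two Abel maps which differ by the chosen section. At a point of a smooth fibre on which that section is non-zero, one of the two maps is non-zero.

Fix a small $\eps>0$ and put $m_0=p^{3/8+\eps}$. Suppose that every integer in the Hasse interval has $N_2>m_0$. By Lemma \ref{L.count}(3), this excludes at most $x^{7/8+\eps+o(1)}$ places of norm up to $x$.

If there is a missing point, it is mobile, and Lemma \ref{L.back} produces at least $p^{3/8}$ missing points. So $n\gg p^{3/16}$. All but $O(1)$ of the $n$ fibres of $\pi$ are smooth, with the chosen section of $J$ non-zero on them. Lemma \ref{L.back} applies to each of these, anomalous or not. Corollary \ref{C.growth} now gives
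\[
n\ge p^{-o(1)}m_0^{4/3}=p^{1/2+4\eps/3-o(1)},
\]
against the bound $n<p^{1/2+\eps}$ proved in part (a). So no point is missing. As $\eps$ is arbitrary, the places of degree one where density fails form a sparse set. \qed

\begin{rem}\label{R.sparse}
Suppose that a fibre has group $\Z/2\times\Z/2^a$. The point $(1,0)$ is then a multiple only of itself, so multiplication along that fibre gives no new way of reaching it. We cannot exclude a small set of points all of whose fibres are of this kind. The primes discarded in part (b) are those for which such group orders are available.
\end{rem}

\section{The geometry of the surface $\calS_3$, and other examples}\label{S.S3}

\subsection{Proof of Theorem \ref{T.triangle}}
As in \cite{CTZ}, we use the coordinates $\xi=x+y\sqrt{-\Delta}$ and $\eta=x-y\sqrt{-\Delta}$. They embed the plane in a $\Q$-form of $\PP^1\times\PP^1$. We add a fourth point $P_4=(\infty,\infty)$. For $i\le3$ put $\xi_i=\xi-\xi(P_i)$ and $\eta_i=\eta-\eta(P_i)$, and put $\xi_4=\eta_4=z_4=1$. The system \eqref{E.system} reads $z_i^2=\xi_i\eta_i$.

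Let $Y$ be the blow-up of $\PP^1\times\PP^1$ at the four points, with exceptional curves $e_i$, and let $H$ be the class of bidegree $(1,1)$. No two of the points lie on a ruling. As the triangle is not degenerate, the four points do not lie on a curve of class $H$. So $Y$ is a del Pezzo surface. Let $A_i,B_i$ be the strict transforms of the two rulings through $P_i$. Let $T_l$ be the strict transform of the curve of class $H$ through the three points other than $P_l$.

The normalization $X$ of $Y$ in the function field of \eqref{E.system} is a Galois cover. Its group is generated by the sign changes $g_1,g_2,g_3$ of $z_1,z_2,z_3$, and we put $g_4=g_1g_2g_3$. The cover is branched exactly along the curves $A_i,B_i$, with inertia $g_i$. These curves meet only at the points $A_i\cap B_j$ with $i\ne j$. So $X$ is smooth. Since $\sum(A_i+B_i)\sim-2K_Y$, its canonical class is numerically trivial, and $X$ is the minimal model $\calS_3$.

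\smallskip

{\tt Six fibrations}. Let $\{i,j,k,l\}=\{1,2,3,4\}$. The function
\[
u_{ij}=\frac{\xi_iz_j}{\xi_jz_i}
\]
has norm $1$ from $\Q(\sqrt{-\Delta})$. So it defines a map $\pi_{ij}$, over $\Q$, from $X$ to a conic with a rational point. Its square $\xi_i\eta_j/(\xi_j\eta_i)$ is the conic bundle on $Y$ of class $H-e_i-e_j$, that is, the pencil of circles or lines through $P_i$ and $P_j$. The curves $A_k,B_k,A_l,B_l$ are sections of this bundle. A general fibre of $\pi_{ij}$ is the cover of a conic, with group $\langle g_k,g_l\rangle$, branched at its four points on these sections. It has genus one.

The involution $g_kg_l$ acts without fixed points on the smooth fibres. So it is the translation by a section of order two of the Jacobian, which is defined over $\Q$ and is non-zero on every smooth fibre.

The singular conics are $A_i+B_j$, $A_j+B_i$, $e_k+T_l$ and $e_l+T_k$. Hence the critical points of $\pi_{ij}$ are those above the six points
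\[
A_i\cap B_j,\quad A_j\cap B_i,\quad A_k\cap B_l,\quad A_l\cap B_k,\quad e_k\cap T_l,\quad e_l\cap T_k .
\]
Each is an ordinary node of its fibre. Indeed, in local coordinates $(a,b)$ on $X$, the map $\pi_{ij}$ has leading term $ab$ above the first two points, and $a^2-b^2$ above the next two. Above the last two, $X\to Y$ is \'etale. So all singular fibres are multiplicative, and $\pi_{ij}$ is not isotrivial.

The curves $e_i$ are pairwise disjoint, and so are the curves $T_l$. The list above then shows that $\pi_{14}$ and $\pi_{24}$ have no common critical point. Thus every point of $X$ is mobile. Moreover $(H-e_1-e_4)+(H-e_2-e_3)=-K_Y$ is ample. So no curve is contracted by both $\pi_{14}$ and $\pi_{23}$, and this pair satisfies (i).

\smallskip

{\tt Rational curves}. Above $e_4$ there are four disjoint curves, on which $(z_1:z_2:z_3)=(1:\pm1:\pm1)$. They are sections of $\pi_{14}$ defined over $\Q$. Take one of them as the zero section $O$, and let $P=g_2(O)$. By Shioda's formula \cite{Sh}, the height of $P$ is $4$ minus the contributions of the fibres on which $O$ and $P$ meet different components.

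Over the conics $A_1+B_4$, $A_4+B_1$ and $e_3+T_2$, the section $O$ meets a component above $B_4$, $A_4$ and $T_2$ respectively. These three curves meet $A_2$ or $B_2$, so the components above them are stable under $g_2$, and there is no contribution. Over $e_2+T_3$ there are two fibres of type $I_4$, each contributing at most $1$. The remaining four nodes lie above $A_2\cap B_3$ and $A_3\cap B_2$. They give at most two reducible fibres, of type $I_2$, each contributing at most $1/2$.

So $P$ has height at least $1$, and its multiples are infinitely many rational curves over $\Q$. All the hypotheses of Theorem \ref{T.main}(b) hold. \qed

\subsection{Proof of Corollary \ref{C.examples}}
In case (1), the three projections have multiplicative fibres, so they are not isotrivial. Their fibres are irreducible, so any two of them satisfy (i). On a smooth fibre $E\subset\PP^1\times\PP^1$, the bundle $\mathcal O(1,-1)$ is non-trivial, since the two projections of $E$ together embed it. This gives sections of the Jacobians which vanish on no smooth fibre. At a point critical for two projections, all the partial derivatives of the equation of $X$ would vanish. So every point is mobile. Condition (ii) follows from the Addendum.

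In case (2), every curve has an infinite orbit under $\mathrm{Aut}(X/k)$, which gives (ii). The mobile points form a non-empty invariant open set, so all points are mobile. By Neumann's lemma, if a group acts with infinite orbits, then any finite set can be moved off itself. So some automorphism $\gamma$ moves the set of components of the singular fibres of the given fibration $\pi$ off itself. Then $\pi$ and $\pi\circ\gamma^{-1}$ are distinct fibrations. A curve contracted by both would have negative self-intersection, and would lie in a singular fibre of each. Hence they satisfy (i). \qed

\end{document}
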